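\documentclass[12pt]{article}
\usepackage[fleqn]{amsmath}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\id}{id}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Universality and Wandering Domains for Rational Surface Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every diffeomorphism of the two-torus that is isotopic to the identity is a smooth limit of restrictions of positive-entropy automorphisms of projective rational surfaces, and that the same holds for families with any finite number of parameters. It follows that an automorphism of a compact complex surface can have a wandering Fatou component, and that it can have infinitely many attracting cycles. The construction also gives a non-elementary group of surface automorphisms with no invariant probability measure, which answers a question of Cantat and Dujardin.
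\end{abstract}

\section{Overview}

In this paper, we ask which kinds of dynamical behavior can occur for an automorphism of a smooth complex projective surface. Positive entropy places strong conditions on the cohomological action of an automorphism, and the known examples come from special algebraic constructions. We show that, on rational surfaces, the dynamics is nevertheless as flexible as the dynamics of smooth surface diffeomorphisms. Throughout, an automorphism is biregular on the whole complex surface, and entropy means topological entropy on the complex surface.

Suppose that \(\sigma\) is a projective surface automorphism with entropy \(\log(\lambda)>0\), and that \(S(t)\) is the minimal polynomial for \(\lambda\). Reschke \cite{res} calls a line bundle \emph{distinguished} if it is annihilated by \(S(\sigma^*)\), and proves that an ample distinguished line bundle exists exactly when \(\sigma\) has no periodic curve. The most restrictive case is the one in which, in addition, \(\lambda\) is quadratic; then some ample \(L\) satisfies
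\[\sigma^*L+(\sigma^{-1})^*L=(\lambda+\lambda^{-1})L.\]
We will say in this case that \(\sigma\) is \emph{polarized}.

Let \(Y\) be the closure of \(\{z_1z_2z_3=1\}\) in \((\PP^1)^3\); it is the blow-up of \(\PP^2\) at three points. We give \(Y\) the real structure \(z_i\mapsto 1/\overline{z_i}\), whose real locus is the torus
\[T=\{z\in Y : |z_1|=|z_2|=|z_3|=1\}.\]
A blow-up of \(Y\) at conjugate pairs of non-real points has the same real locus.

\begin{theorem}\label{main}
Let \(k\geq0\), let \((g_t)_{t\in[-1,1]^k}\) be a smooth family of diffeomorphisms of \(T\) isotopic to the identity, and let \(\mathcal U\) be a neighborhood of this family in the \(C^\infty\) topology. Then there are real-analytic families of real surfaces \(X_t\) and real automorphisms \(\sigma_t\) of \(X_t\), for \(t\in[-1,1]^k\), with the following properties:
\begin{description}
\item[1)] \(X_t\) is the blow-up of \(Y\) at \(64(k+2)\) distinct non-real points;
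\item[2)] \(\sigma_t\) has positive entropy and is polarized; and
\item[3)] The family \((\sigma_t|_T)\) belongs to \(\mathcal U\).
\end{description}
\end{theorem}

Koll\'ar and Mangolte \cite{km} proved that diffeomorphisms of real rational surfaces can be approximated by \emph{birational} maps with non-real points of indeterminacy. Such a map need not become an automorphism after any sequence of blow-ups, and Moncet \cite{mon} found obstructions to approximation by the automorphisms of a fixed surface. In Theorem \ref{main} the surface depends on \(\mathcal U\), but its Picard rank does not. Families of rational surface automorphisms with arbitrarily many parameters were constructed by Bedford and Kim \cite{bk2}; the point here is that the dynamics of the family can be prescribed.

The Fatou set of \(\sigma\) is the largest open set on which the forward iterates of \(\sigma\) form a normal family; a component of this set is wandering if its iterates are pairwise disjoint. The Fatou components previously found for automorphisms with positive entropy include attracting basins and rotation domains. (See \cite{mcm}, \cite{bk3}, and \cite{cao}.) By theorems of Sullivan \cite{sul} and Fatou, a rational map of \(\PP^1\) has no wandering component and only finitely many attracting cycles. Both statements fail for projective surface automorphisms.

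\begin{theorem}\label{wander}
There is a smooth complex projective rational surface with a polarized automorphism that has a wandering Fatou component.
\end{theorem}

\begin{theorem}\label{sinks}
There is a smooth complex projective rational surface with a polarized automorphism that has infinitely many attracting cycles.
\end{theorem}

To our knowledge, neither phenomenon was known for an automorphism of any compact K\"ahler surface. Rationality is necessary in both theorems: by Cantat's classification \cite{can}, a positive-entropy automorphism of a non-rational surface preserves a finite measure of full support. Wandering components were first constructed for endomorphisms of \(\PP^2\) in \cite{abdpr}, and for polynomial automorphisms of \(\C^2\) by Berger and Biebler \cite{bb}; for infinitely many attracting cycles in these two settings, see \cite{buz}. None of those maps is birationally conjugate to an automorphism of a compact surface. We obtain Theorems \ref{wander} and \ref{sinks} by using Theorem \ref{main} to meet the hypotheses of the bifurcation theorems of Berger and Biebler and of Newhouse and Robinson. (See \S 5.)

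A group of surface automorphisms is non-elementary if its action on cohomology contains a non-abelian free group. Cantat and Dujardin ask whether such a group can fail to have an invariant probability measure. (See \cite{cd}, \S 1.5.)

\begin{theorem}\label{measure}
There is a blow-up \(X\) of \(\PP^2\) at nineteen points with a non-elementary group of automorphisms that preserves no Borel probability measure on \(X(\C)\).
\end{theorem}

All of our automorphisms are words in three de Jonqui\`eres involutions. Groups generated by involutions were used to produce positive entropy by Blanc \cite{bla}, whose involutions fix a common cubic, and by Lesieutre \cite{les}, who composed three Bertini involutions to obtain automorphisms with no periodic curves. (The first rational examples with no periodic curves are in \cite{bk1}.) Our involutions are small deformations of three automorphisms of \(Y\), in which new base points appear four at a time in certain fibers; a transversality calculation shows that the three involutions can be given the same base points. The relations among the undeformed involutions then become automorphisms close to the identity, and high powers of these approximate flows. The passage from maps near the identity to flows, and from Lie brackets to density, is a known technique; compare \cite{lr}, \cite{al}, and \cite{km}.

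We construct the surfaces in \S 2 and compute the cohomological actions in \S 3. We prove Theorem \ref{main} in \S 4, Theorems \ref{wander} and \ref{sinks} in \S 5, and Theorem \ref{measure} in \S 6.

\section{Surfaces with Three Involutions}

In this section, we deform each of three involutions of \(Y\) (\S 2.2) and match their base points (\S 2.3). We then record the first variation of the deformation (\S 2.4) and its real form (\S 2.5).

\subsection{Blocks of Points}

Indices \(i\) are taken modulo three, and we also write \((u,v,w)\) for \((z_1,z_2,z_3)\). The map \((u,v)\) presents \(Y\) as the blow-up of \(\PP^1\times\PP^1\) at \((0,\infty)\) and \((\infty,0)\). Fix \(c\in\C^*\), and set \(c_1=c_2=1\) and \(c_3=c\). Let \(s_i\) be the involution of \(Y\) that fixes \(z_i\) and replaces \((z_{i+1},z_{i+2})\) with \((c_iz_{i+2},z_{i+1}/c_i)\); so
\[s_1=(u,w,v),\qquad s_2=(w,v,u),\qquad s_3=(cv,u/c,w),\]
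and \((s_is_j)^3=\id\) for all \(i\) and \(j\). Set \(h_i=z_{i+1}+c_iz_{i+2}\).

\textbf{Definition.} A \emph{block} is a set of sixteen points
\[\{z\in Y : z_i^4=\alpha_i \text{ for } i=1,2,3\},\]
where \(\alpha_1\alpha_2\alpha_3=1\) and \(\alpha_{i+1}\neq c_i^4\alpha_{i+2}\) for each \(i\).

Let \(P\) be a non-empty finite union of blocks such that, for each \(i\), different blocks have different values of \(\alpha_i\). Let \(n=|P|\). A fiber of \(z_i\) is \emph{special} if it meets \(P\), in which case it contains exactly four points of \(P\). Let \(Z_i\) be the union of the special fibers of \(z_i\).

\subsection{Deformations of One Involution}

We describe the deformations of \(s_1\). We keep \(c_1\) in the formulas, so that the other two cases follow by cyclic permutation of the indices.

To each special fiber of \(u\), attach eight parameters \((a,\eps,A_1,A_2,B_1,B_2,C_1,C_2)\) and the function \(\eta=\eps(u+a)/(u-a)\). Summing over the special fibers, define rational functions of \(u\) by
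\begin{align*}
A&=1+\sum(A_1\eta+A_2\eta^2),\\
B&=\sum(\eta-\eps)(B_1+B_2\eta),\\
C&=-c_1+\sum(C_1\eta+C_2\eta^2).
\end{align*}
They determine a birational involution
\begin{equation}\label{inv}
\sigma_1(u,v)=\left(u,\ \frac{uBv-C}{uAv-uB}\right),
\end{equation}
with fixed curve \(Av-2B+Cw=0\). If every \(\eps\) is zero, then \(\sigma_1=s_1\).

The four points of \(P\) in a special fiber have the form \((a,\zeta v,w/\zeta)\) with \(\zeta^4=1\). So the square of \(\rho=c_1w/v\) is the same at all four, and \(\rho^4\neq1\). We take as base values of the parameters this value of \(a\), together with \(\eps=A_1=B_2=C_1=0\) and
\[A_2=\frac{a\rho^2}{c_1(1-\rho^2)},\qquad B_1=\frac{1+\rho^2}{1-\rho^2},\qquad C_2=\frac{a}{1-\rho^2}.\]
Let \(U_1\) be a small neighborhood of the resulting base point in the space of all of the parameters.

Near a given special fiber, we use \(\eta\) as a coordinate by substituting
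\begin{equation}\label{coord}
u=a(\eta+\eps)/(\eta-\eps).
\end{equation}
For \(\eta\) in a compact subset of \(\C^*\), the functions \(A\), \(B\), \(C\), and \(\Delta=AC-uB^2\) are then holomorphic in \(\eta\) and the parameters. At the base point, \(u=a\) and
\begin{equation}\label{conic}
(A,B,C)=(1+A_2\eta^2,\ B_1\eta,\ -c_1+C_2\eta^2).
\end{equation}
If \(p=(a,v,w)\in P\), then substitution of \(\eta=h_1(p)=v(1+\rho)\) in (\ref{conic}) gives
\begin{equation}\label{double}
Av=B=Cw=v(1+\rho^2)/(1-\rho)\neq0,
\end{equation}
and hence \(\Delta=0\). The four values of \(h_1\) in the fiber are \(\pm v(1+\rho)\) and \(\pm\sqrt{-1}\,v(1-\rho)\), which are distinct and non-zero. At the base point, \(\Delta\) is a polynomial in \(\eta\) of degree at most four with constant term \(-c_1\); so these four roots are simple, and they continue holomorphically over \(U_1\). To the continuation of the root \(h_1(p)\), we assign the point of \(Y\) with \(u\) given by (\ref{coord}) and \(v=B/A\). This defines a holomorphic map
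\[\Phi_1:U_1\rightarrow Y^P\]
that sends the base point to the configuration \(P\).

\begin{proposition}\label{lift}
Suppose that every \(\eps\) is non-zero at \(x\in U_1\). Then \(\sigma_1\) lifts to an automorphism of the blow-up of \(Y\) at \(\Phi_1(x)\). The map \(u\) on this surface has \(n+2\) singular fibers, and \(\sigma_1\) exchanges the two components of each of them.
\end{proposition}

\emph{Proof:} Let \(Q=\prod(u-a)^2\), which has degree \(n/2\). The map (\ref{inv}) is given by the polynomial matrix
\[Q\begin{pmatrix}uB&-C\\uA&-uB\end{pmatrix},\]
which has trace zero, degree \(n/2+1\), and determinant \(uQ^2\Delta\). Since \(B(\infty)=0\) and \(A(\infty)C(\infty)\neq0\), the polynomial \(Q^2\Delta\) has degree \(n\). By (\ref{coord}), the \(u\)-coordinates of the points of \(\Phi_1(x)\) are \(n\) distinct non-zero roots of it. So the homogenized determinant has exactly \(n+2\) zeros, including \(0\) and \(\infty\), and all of them are simple.

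Near a simple zero \(u_0\) of the determinant, the matrix is \(\mathrm{diag}(u-u_0,1)\) up to invertible factors on both sides. So \(\sigma_1\) is an elementary transformation there: it blows up the point given by the kernel of the matrix, and contracts the fiber to the point given by the image. Because the trace is zero, these two points coincide. Thus \(\sigma_1\) is regular on the blow-up at this point, and exchanges the components of the fiber. The kernels give \((0,\infty)\), \((\infty,0)\), and the points of \(\Phi_1(x)\). \(\Box\)

The argument at \(u=0\) and \(u=\infty\) does not require \(\eps\neq0\). So, on a neighborhood of any compact subset of \(Y-Z_1\), the map \(\sigma_1\) is holomorphic jointly in the point and in parameters near the base point.

A tangent vector to \(Y^P\) at \(P\) is a triple \(\xi=(\xi_1,\xi_2,\xi_3)\) of functions on \(P\) with \(\xi_1+\xi_2+\xi_3=0\), where \(\xi_i\) is the variation of \(\log(z_i)\). Let \(S_i\) be the space of functions on \(P\) of the form
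\begin{equation}\label{space}
\phi_i(z_i)+\psi_i(z_i)/h_i.
\end{equation}
An element of \(S_i\) determines the values of \(\phi_i\) and \(\psi_i\) on the special fibers.

\begin{proposition}\label{image}
The image of \(d\Phi_1\) at the base point is \(\{\xi:\xi_1\in S_1\}\). The variation of the parameter \(\eps\) attached to a special fiber \(\{u=a\}\) is \(\psi_1(a)/2\).
\end{proposition}

\emph{Proof:} Differentiating (\ref{coord}) at \(\eps=0\) gives \(\xi_1=\delta a/a+2\delta\eps/h_1\). So it suffices to show that, with every \(\eps\) equal to zero, the four points in a special fiber can be moved freely along the fiber. Since \(B_1\neq0\) and \(c_1A_2+C_2\neq0\), formula (\ref{conic}) parametrizes a smooth plane conic. It passes through \([1:0:-c_1]\) and, by (\ref{double}), through the four points \([1/v:1:1/w]\). If the four points of the fiber are moved slightly, then there is a unique conic through the five corresponding points of the plane. This conic varies holomorphically, and (\ref{conic}) extends to a holomorphic family of parametrizations taking the value \((1,0,-c_1)\) at \(\eta=0\). Their coefficients are the required values of \(A_j\), \(B_j\), and \(C_j\). \(\Box\)

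\subsection{From One Involution to Three}

Define \(\sigma_i\) and \(\Phi_i:U_i\rightarrow Y^P\) in the same way for \(i=2\) and \(i=3\). Let
\[M=\{(x_1,x_2,x_3)\in U_1\times U_2\times U_3:\Phi_1(x_1)=\Phi_2(x_2)=\Phi_3(x_3)\},\]
and let \(o\in M\) be the base point. For \(x\in M\), let \(X_x\) be the blow-up of \(Y\) at the common configuration. We call \(x\) \emph{regular} if all of its parameters \(\eps\) are non-zero; in this case \(\sigma_1\), \(\sigma_2\), and \(\sigma_3\) are automorphisms of \(X_x\). We call \(\xi\) \emph{admissible} if \(\xi_i\in S_i\) for each \(i\).

\begin{proposition}\label{smooth}
The space \(M\) is smooth at \(o\), and the variations of \(P\) induced by vectors in \(T_oM\) are precisely the admissible ones.
\end{proposition}

\emph{Proof:} By Proposition \ref{image}, the map \(\Phi_1\times\Phi_2\times\Phi_3\) is transverse to the diagonal at \(o\) if \(\xi\mapsto(\xi_i \bmod S_i)_i\) is surjective; this holds if \(S_1+S_2+S_3=\C^P\). The question splits over the blocks. On one block, the sixteen monomials
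\[1,\qquad z_i,\ z_i^2,\ z_i^3,\qquad z_j/z_i\ \ (j\neq i)\]
are multiples of the sixteen characters of \((\Z/4\Z)^2\), and so they form a basis for the functions. The first ten lie in \(S_1+S_2+S_3\). So do the last six, because
\begin{align*}
z_{i+1}^3-c_iz_{i+1}/z_i&=(\alpha_{i+1}-c_i^2z_i^{-2})/h_i\in S_i,\\
z_{i+2}/z_i-c_iz_{i+2}^3&=(z_i^{-2}-c_i^2\alpha_{i+2})/h_i\in S_i.
\end{align*}
Both claims follow from transversality and Proposition \ref{image}. \(\Box\)

We will use three explicit admissible variations, each supported on a single block. On the block, the functions \(\chi=w^{-3}-u/w+u^3/c\) and \(\chi'=w/u-w^3-cu^{-3}\) lie in \(S_1\cap S_3\), and \(\chi''=v^{-3}-u/v+u^3\) lies in \(S_1\cap S_2\); indeed,
\begin{equation}\label{chi}
\begin{aligned}
\chi&=\frac{u^3}{c}+\frac{u(\alpha_2u^2-1)}{h_1}=w^{-3}+\frac{\alpha_1-c^2w^{-2}}{c\,h_3},\\
\chi'&=-cu^{-3}+\frac{u^{-2}-\alpha_3}{h_1}=-w^3+\frac{w(1-c^2\alpha_2w^2)}{h_3},\\
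\chi''&=u^3+\frac{u(\alpha_3u^2-1)}{h_1}=v^{-3}+\frac{\alpha_1-v^{-2}}{h_2}.
\end{aligned}
\end{equation}
So \((\chi,0,-\chi)\), \((\chi',0,-\chi')\), and \((\chi'',-\chi'',0)\) are admissible. By the definition of a block, none of the numerators over the \(h_i\) in (\ref{chi}) vanishes on the block. Hence no parameter \(\eps\) has zero differential on \(T_oM\), and the regular parameters accumulate at \(o\).

\subsection{First Variations}

Let \(\partial\) be the vector field \(v\,\partial/\partial v\) in the coordinates \((u,v)\), and let \(\tau=s_1s_2\), which permutes the coordinates cyclically. Along a vector \(e\in T_oM\), the first variations of \(A\) and \(C\) as functions of \(u\) are zero, while
\[\delta B=\sum\frac{a\,\psi_1(a)B_1}{u-a}.\]
To first order, the second coordinate in (\ref{inv}) is \(w(1+u\,\delta B\,(v+w))\). So the derivative of \(\sigma_1s_1\) along \(e\) is the vector field
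\begin{equation}\label{W}
W=u\,\delta B(u)\,(v+w)\,\partial.
\end{equation}
If \(\psi_2=0\), then the derivative of \(\sigma_2\) is zero. In this case, the derivative of \((\sigma_1\sigma_2)^3\) is
\begin{equation}\label{V}
V=W+\tau_*W+\tau^2_*W
\end{equation}
near every point whose orbit under \(\langle s_1,s_2\rangle\) avoids \(Z_1\cup Z_2\).

On a special fiber \(\{u=a\}\), we have \(\rho^2=1/(\alpha_2a^2)=\alpha_3a^2\). Also, the sum of \(a^j/(u-a)\) over the fourth roots of \(\alpha_1\) is \(4\alpha_1u^{j-1}/(u^4-\alpha_1)\) for \(1\leq j\leq4\). It follows that
\begin{equation}\label{dB}
\begin{aligned}
\delta B&=4\alpha_1(\alpha_2u^3+u)/(u^4-\alpha_1)&&\text{for }\xi=(\chi,0,-\chi),\\
\delta B&=4(u^2+\alpha_1\alpha_3)/(u^4-\alpha_1)&&\text{for }\xi=(\chi',0,-\chi').
\end{aligned}
\end{equation}

\subsection{Real Structures}

Suppose that \(|c|=1\), so that each \(s_i\) is real. Suppose also that the blocks of \(P\) come in conjugate pairs, with every \(|\alpha_i|\neq1\); so no special fiber meets \(T\). Write \(\phi^\dagger(u)=\overline{\phi(1/\overline u)}\). The equation of the fixed curve shows that the conjugate of the involution with data \((A,B,C)\) has data \(-c_1(C^\dagger,B^\dagger/u,A^\dagger)\). These data are of the same form as before: the parameters attached to a special fiber become the parameters
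\[\left(1/\overline a,\ -\overline\eps,\ -c_1\overline{C_j},\ -c_1\overline{aB_j},\ -c_1\overline{A_j}\right)\]
attached to the conjugate fiber, in place of \((a,\eps,A_j,B_j,C_j)\). This rule is an anti-holomorphic involution of the parameter space.

In the real case, we use the base values from \S 2.2 for one block in each pair, and their conjugates for the other. All of the calculations at the base point were made block by block; so they hold for the conjugate blocks by conjugation. Now \(M\) has a real structure fixing \(o\), and \(X_x\) and the \(\sigma_i\) are real whenever \(x\) is real. By averaging, every real admissible variation is induced by a real vector in \(T_oM\).

\section{Cohomological Actions}

In this section, we show that most words in the three involutions are polarized. Let \(x\in M\) be regular, let \(X=X_x\), and let \(\Gamma=\langle\sigma_1,\sigma_2,\sigma_3\rangle\).

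\subsection{Positive Entropy}

Let \(K\) be the canonical class of \(X\), and let \(F_i\) be the class of a fiber of \(z_i\); so \(K^2=6-n\), \(K.F_i=-2\), and \(F_i.F_j=1\) for \(i\neq j\). The classes \(D_i=(n-6)F_i-2K\) satisfy
\[D_i.K=0,\qquad D_i^2=4(n-6),\qquad D_i.D_j=(n-2)(n-6)\ \ (i\neq j).\]
Thus they span a subspace \(N\subseteq\NS(X)\otimes\R\) of signature \((1,2)\). Let \(\mathbb H\) be the associated hyperbolic plane.

\begin{proposition}\label{group}
The group \(\Gamma\) is the free product of the three groups \(\langle\sigma_i\rangle\), and it acts faithfully and discretely on \(\mathbb H\). The quotient has one end, a funnel whose closed geodesic corresponds to \(\sigma_1\sigma_2\sigma_3\). Every element of infinite order has entropy \(\log(\lambda)>0\) with \(\lambda\) quadratic.
\end{proposition}

\emph{Proof:} The differences of the components of the singular fibers of \(z_i\) are \(n+2\) independent classes negated by \(\sigma_i^*\). Since \(X\) has Picard rank \(n+4\), it follows that \(\sigma_i^*\) is the identity on \(\langle F_i,K\rangle=\langle D_i,K\rangle\) and is \(-1\) on the orthogonal complement. So \(\Gamma\) acts on \(N^\perp\) through a group of order two, and \(\sigma_i^*\) acts on \(\mathbb H\) as the half-turn about the point given by \(D_i\).

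These three points form an equilateral triangle whose side \(d\) has \(\cosh(d)=(n-2)/4\geq7/2\). Its circumradius \(r\) satisfies \(\cosh(d)=1+\frac32\sinh^2(r)\). Through each vertex, draw the geodesic perpendicular to the radius. Since
\[\sinh^2(r)+\tfrac12\cosh^2(r)=\cosh(d)-\tfrac12>1,\]
these geodesics are at positive distance from one another. By ping-pong, the region between them is a fundamental domain for a faithful action of the free product. The quotient is a disk with three cone points and one funnel, and there are no parabolic elements. An element of infinite order therefore has eigenvalues \(\lambda>1\), \(1\), and \(\lambda^{-1}\) on the rational subspace \(N\); so \(\lambda+\lambda^{-1}\) is an integer. The entropy is \(\log(\lambda)\) by the theorem of Gromov and Yomdin. (See \cite{res}, \S 2.4.) \(\Box\)

\subsection{Ample Line Bundles}

\begin{proposition}\label{polar}
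Suppose that \(x\) is sufficiently close to \(o\). Then every element of \(\Gamma\) given by a cyclically reduced word containing \((\sigma_i\sigma_j)^3\), for some \(i\neq j\), is polarized.
\end{proposition}

\emph{Proof:} In \(\PP^2\), a block is a fiber of the map that raises each coordinate to the fourth power; so it is the transverse intersection of two quartics. The pencil spanned by these quartics gives a nef class on \(X_o\) whose intersection with the canonical class is \(-12+16>0\). So \(X_o\) has an ample class \(H\) with \(H.K>0\). Since ampleness is an open condition, the same is true of \(X\).

If \(E\) is an irreducible curve on \(X\), then the class of \(E+\sigma_1(E)\) is \(bF_1-b'K\) for some real numbers \(b\) and \(b'\). Intersection with \(F_1\) gives \(b'\geq0\), and intersection with \(H\) then gives \(b>0\). So \(2D_1.E=bD_1.F_1=4b>0\). By the Nakai--Moishezon criterion, \(D_1\) is ample. It follows that the points of the limit set of \(\Gamma\) are represented by nef classes, and so are the points of its convex hull. A class in the interior of the convex hull is the sum of a nef class and a positive multiple of \(D_1\), and hence is ample.

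A word \(\sigma\) as in the statement has infinite order and is not conjugate to a power of \(\sigma_1\sigma_2\sigma_3\). So its axis lies in the interior of the convex hull, and the sum of suitable eigenvectors of \(\sigma^*\) for \(\lambda\) and \(\lambda^{-1}\) is ample. A periodic curve would have zero intersection with both eigenvectors; so there is none. By Proposition \ref{group} and Theorem 1.2 of \cite{res}, \(\sigma\) is polarized. \(\Box\)

\section{Approximation of Diffeomorphisms}

In this section, we prove Theorem \ref{main}. Let \(I=[-1,1]^k\), and take \(c\) to be a number of modulus one that is not a root of unity. We identify complex vector fields on \(T\) with sections of the holomorphic tangent bundle of \(Y\) along \(T\); the Fourier modes on \(T\) are the monomials in \(u\), \(v\), and \(w\).

\subsection{Choice of Parameters}

For a block with \(|\alpha_1|>1\), the first formula in (\ref{dB}) gives the function
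\[R_\alpha(u)=u\,\delta B=-4(u^2+\alpha_2u^4)\sum\nolimits_{m\geq0}(u^4/\alpha_1)^m\]
on \(|u|=1\). Its coefficients of \(u^4,u^6,\dots,u^{2k+6}\) are multiples of distinct monomials in \(\alpha_1^{-1}\) and \(\alpha_2\); so the vectors formed by these coefficients span \(\C^{k+2}\) as the block varies. Choose \(2k+4\) blocks \(\alpha\), and numbers \(\theta_\alpha\in\C^*\), for which the coefficient vectors of the functions \(\theta_\alpha R_\alpha\) form a basis over \(\R\). This is an open condition. So we may assume that the union \(P\) of these blocks and their conjugates satisfies the requirements of \S 2.1 and \S 2.5. Then \(n=64(k+2)\).

Let \(e_\alpha\in T_oM\) be a real vector that induces \(\theta_\alpha(\chi,0,-\chi)\) on the block \(\alpha\), the conjugate variation on the conjugate block, and zero on the other blocks. Let
\[e(t)=\sum\nolimits_\alpha b_\alpha(t)e_\alpha,\]
where the \(b_\alpha\) are the real affine functions on \(I\) for which the coefficients \(r_m(t)\) of \(\sum b_\alpha(t)\theta_\alpha R_\alpha\) satisfy
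\begin{equation}\label{coeff}
(r_4,r_6,r_8,\dots,r_{2k+6})=(1,1,t_1,\dots,t_k).
\end{equation}
For each parameter \(\eps\), the numbers \(d\eps(e(t))\) lie in a fixed real line through the origin in \(\C\), because only one \(\alpha\) contributes to them. By the end of \S 2.3, each of the chosen blocks has an admissible variation whose \(\psi_i\) vanish nowhere on the block. Multiplying these by general complex numbers and extending by conjugation, we obtain a real vector \(e'\in T_oM\) such that each \(d\eps(e')\) lies off the corresponding line.

Identify \(M\) with a neighborhood of zero in \(T_oM\) by a holomorphic chart that respects the real structure and is tangent to the identity. For small \(\kappa>0\), set
\[x(\kappa,t)=\kappa^2e(t)+\kappa^3e'.\]
At this real point, \(\eps=\kappa^2d\eps(e(t))+\kappa^3d\eps(e')+O(\kappa^4)\). So \(x(\kappa,t)\) is regular for all \(t\in I\) once \(\kappa\) is small.

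\subsection{From Automorphisms to Vector Fields}

Let \(\mathcal G\) be the group of smooth families of diffeomorphisms of \(T\) indexed by \(I\), with a metric that defines the \(C^\infty\) topology. The involutions at the parameters \(x(\kappa,t)\) give three elements of \(\mathcal G\); let \(\Gamma_\kappa\) be the group that they generate. The set
\[\mathcal H=\{g\in\mathcal G:\mathrm{dist}(g,\Gamma_\kappa)\rightarrow0\text{ as }\kappa\rightarrow0\}\]
is a closed subgroup of \(\mathcal G\). It contains the constant families \(s_1\), \(s_2\), and \(s_3\). So it contains the permutations of the coordinates and the translations by \((c,c^{-1},1)\) and \((1,c,c^{-1})\), and hence all translations of \(T\).

We use the convergence of Euler's method, applied to jets of every order, in the following form: if \(g_\delta\in\mathcal G\) satisfies \(g_\delta=\id+\delta Z+o(\delta)\) in every \(C^r\) norm, then \(g_\delta^{\lfloor s/\delta\rfloor}\) converges in \(\mathcal G\) to the flow \(\exp(sZ)\) as \(\delta\rightarrow0^+\). Let \(\mathfrak h\) be the set of smooth families of real vector fields on \(T\) whose flows lie in \(\mathcal H\). Applying Euler's method to products and commutators of flows shows that \(\mathfrak h\) is a Lie algebra. It is closed, and it is invariant under \(\mathcal H\). By averaging over translations, its complexification \(\mathfrak h_\C\) contains every Fourier component of each of its elements.

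\begin{proposition}\label{modes}
For \(m=4,6,\dots,2k+6\), the algebra \(\mathfrak h_\C\) contains
\[r_m u^mv\,\partial,\qquad r_m u^{m-1}v^{-1}\partial,\qquad r_m u^{-m}v^{-1}\partial,\qquad r_m u^{1-m}v\,\partial.\]
\end{proposition}

\emph{Proof:} The vectors \(e(t)\) have \(\psi_2=0\). So, by (\ref{V}),
\[(\sigma_1\sigma_2)^3=\id+\kappa^2(W+\tau_*W+\tau_*^2W)+O(\kappa^3)\]
in every \(C^r\) norm on \(I\times T\). By Euler's method, \(W+\tau_*W+\tau_*^2W\) belongs to \(\mathfrak h\).

The chosen blocks contribute \(R(u)(v+w)\partial\) to \(W\), where \(R=\sum_{m\geq2}r_m(t)u^m\). Their conjugates contribute the conjugate field \(-uR^\dagger(u)(v+w)\partial\), and \(uR^\dagger\) involves only negative powers of \(u\). So the Fourier components of \(W\) at \(u^mv\) and \(u^mw\), for \(m\geq4\), are \(r_mu^mv\,\partial\) and \(r_mu^mw\,\partial\).

Every monomial \(u^{m_1}v^{m_2}w^{m_3}\) in \(W\) has \(|m_2-m_3|=1\). So every monomial in \(\tau_*W\) or \(\tau_*^2W\) has \(|m_1-m_2|=1\) or \(|m_1-m_3|=1\), and is therefore different from \(u^mv\) and \(u^mw\) when \(m\geq4\). This gives the first two fields in the statement. Since the \(r_m\) in (\ref{coeff}) are real, the last two are the negatives of their conjugates. \(\Box\)

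\subsection{From Vector Fields to Diffeomorphisms}

\begin{proposition}\label{all}
The algebra \(\mathfrak h\) contains every smooth family of real vector fields on \(T\).
\end{proposition}

\emph{Proof:} Write \(E_m^\pm=u^mv^{\pm1}\partial\) and \(E_m^0=u^m\partial\); so
\[[E_l^-,E_m^+]=2E_{l+m}^0\qquad\text{and}\qquad[E_l^0,E_m^\pm]=\pm E_{l+m}^\pm.\]
Since \(r_4=r_6=1\), Proposition \ref{modes} shows that \(\mathfrak h_\C\) contains \(E_m^+\) for \(m=4,6,-3,-5\) and \(E_m^-\) for \(m=3,5,-4,-6\). So it contains \(E^0_{\pm2}\) and \(E^0_{\pm7}\). Since two and seven are coprime, it contains every \(E_m^\pm\), and then every \(E_m^0\).

Let \(\partial'=u\,\partial/\partial u\) in the coordinates \((u,v)\). The exchange of \(u\) and \(v\) preserves \(\mathfrak h_\C\); so \(v^m\partial'\) and \(uv^m\partial'\) lie in \(\mathfrak h_\C\) for all \(m\). The identity
\begin{equation}\label{bracket}
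[v^m\partial',E_l^0]-[uv^m\partial',E_{l-1}^0]=u^lv^m\partial
\end{equation}
and another exchange of \(u\) and \(v\) show that \(\mathfrak h_\C\) contains the space \(\mathcal W\) of all Laurent polynomial vector fields that do not depend on \(t\).

Suppose that \(\phi(t)E_m^+\in\mathfrak h_\C\) for some function \(\phi\) and some \(m\). Brackets with the \(E_l^-\) give every \(\phi E_l^0\), and then (\ref{bracket}) gives \(\phi\mathcal W\subseteq\mathfrak h_\C\). Since \([\phi E_0^0,\phi'E_0^+]=\phi\phi'E_0^+\), the functions \(\phi\) with this property form an algebra. By (\ref{coeff}) and Proposition \ref{modes}, this algebra contains \(1,t_1,\dots,t_k\). So \(\mathfrak h_\C\) contains \(\C[t_1,\dots,t_k]\otimes\mathcal W\), which is dense in the \(C^\infty\) topology. \(\Box\)

\emph{Proof of Theorem \ref{main}:} Since \(I\) is contractible, the family \(g=(g_t)\) is joined to the identity by a smooth path in \(\mathcal G\). So it is the time-one map of a time-dependent family of vector fields, and hence is a limit of finite products of flows. By Proposition \ref{all}, \(g\in\mathcal H\). Thus there are reduced words \(\gamma_\kappa\) in the involutions whose values in \(\Gamma_\kappa\) converge to \(g\). Choose \(\sigma_i\) different from the last letter of \(\gamma_\kappa\), and \(\sigma_j\) different from both \(\sigma_i\) and the first letter. Then \(\gamma_\kappa(\sigma_i\sigma_j)^3\) is cyclically reduced; and it also converges to \(g\), because \((s_is_j)^3=\id\). For a sufficiently small \(\kappa\), let \(X_t=X_{x(\kappa,t)}\) and let \(\sigma_t\) be the automorphism given by this word. Properties (1) and (3) hold by construction, and (2) follows from Propositions \ref{group} and \ref{polar}. \(\Box\)

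\section{Fatou Components}

In this section, we recall two theorems about homoclinic bifurcations (\S 5.1) and deduce Theorems \ref{wander} and \ref{sinks} (\S 5.2).

\subsection{Homoclinic Tangencies}

Let \((f_t)_{t\in\R^k}\) be a smooth family of diffeomorphisms of a real surface. Suppose that \(f_0\) has an area-contracting periodic saddle with \(k\) different orbits of quadratic homoclinic tangency. Near the \(j\)-th tangency, the stable and unstable arcs of \(f_t\) are graphs of functions whose difference has a unique critical value \(\mu_j(t)\). We will call the family a \emph{non-degenerate unfolding} if \((\mu_1,\dots,\mu_k)\) is a local diffeomorphism at \(t=0\).

A point is asymptotically stable if the forward orbits of all nearby points are asymptotic to its own. A \emph{stable component} is a component of the set of such points.

\begin{theorem}[\cite{bb}, Theorem C]\label{BB}
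In a non-degenerate unfolding with \(k=5\), there are arbitrarily small parameters \(t\) for which \(f_t\) has a wandering stable component, each orbit in which accumulates on every point of a horseshoe. If \(f_t\) is real-analytic, then this component is the real trace of a wandering Fatou component that is a stable component for the complex extension of \(f_t\).
\end{theorem}

\begin{theorem}[\cite{new} and \cite{rob}]\label{NR}
In a non-degenerate unfolding with \(k=1\), there are arbitrarily small parameters \(t\) for which \(f_t\) has infinitely many hyperbolic attracting periodic orbits.
\end{theorem}

\subsection{Proofs of Theorems}

\begin{proposition}\label{unfold}
For every \(k\geq1\), there is a family of polarized real automorphisms of rational surfaces with real locus \(T\) whose restriction to \(T\) is a non-degenerate unfolding with \(k\) parameters.
\end{proposition}

\emph{Proof:} Let \(g\) be the time-one map of a smooth vector field on \(T\) that has an area-contracting saddle with a homoclinic loop. Take coordinates \((x,y)\) on a small box around a short arc \(\{y=0\}\) of the loop, contained in a fundamental domain. Compose \(g\) with a family of small diffeomorphisms supported in the box that send this arc to the graph
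\[y=\delta\sum\nolimits_{j=1}^k\beta_j(x)\left((x-x_j)^2+t_j\right),\]
where \(\delta>0\) is small and the \(\beta_j\) are bump functions with disjoint supports, each equal to one near \(x_j\). The result is a non-degenerate unfolding \((g_t)\) with \(\mu_j=\delta t_j\).

Apply Theorem \ref{main} to \((g_t)\). Compact arcs of stable and unstable manifolds, together with their dependence on \(t\), vary continuously with the family in the \(C^3\) topology. So, for a close enough approximation \((\sigma_t)\), the saddle is still area-contracting, the critical points are still non-degenerate, and \((\mu_1,\dots,\mu_k)\) is \(C^1\)-close to \(\delta t\). This map therefore has a zero at which it is a local diffeomorphism. Reparametrize a small ball around this zero by \(\R^k\). \(\Box\)

\emph{Proof of Theorem \ref{wander}:} Apply Theorem \ref{BB} to the family from Proposition \ref{unfold} with \(k=5\). We obtain a polarized automorphism \(\sigma\) of a surface \(X\) and a ball \(U\) in its Fatou set such that all orbits from \(U\) are asymptotic and accumulate on a horseshoe. We check that the Fatou component \(\Omega\subseteq X\) containing \(U\) is wandering. Every limit of iterates of \(\sigma\) on \(\Omega\) is constant on \(U\), and hence on \(\Omega\). If \(\sigma^m(\Omega)=\Omega\) for some \(m\geq1\), then the orbits of any \(z\in U\) and of \(\sigma^m(z)\) would be asymptotic; but then \(\sigma^m\) would fix every point of the horseshoe, which is impossible. Since \(\sigma\) is invertible, the iterates of \(\Omega\) are pairwise disjoint. \(\Box\)

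\emph{Proof of Theorem \ref{sinks}:} Apply Theorem \ref{NR} to the family from Proposition \ref{unfold} with \(k=1\). At a point of \(T\), the differential of a real automorphism is the complexification of the differential of its restriction to \(T\). So each of the resulting periodic orbits is attracting in the complex surface. \(\Box\)

\section{Invariant Measures}

In this section, we prove Theorem \ref{measure}. We show that a limit of invariant measures as \(x\rightarrow o\) would be carried by a finite set (\S 6.1), and then that it could have no atoms (\S 6.2 and \S 6.3). No real structure is used.

Take \(c=2\), and let \(P\) be the single block with \(\alpha=(3^8,5^8,15^{-8})\); so \(Z_i\cap Z_j=P\) for \(i\neq j\). Let \(x(\kappa)\) be a holomorphic curve in \(M\) with \(x(0)=o\) and with a general tangent vector \(e\); the precise conditions on \(e\), given below, exclude finitely many proper linear subspaces of \(T_oM\). By \S 2.3, \(x(\kappa)\) is regular for small \(\kappa>0\). Write \(X_\kappa=X_{x(\kappa)}\).

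Suppose that, along a sequence \(\kappa\rightarrow0^+\), there are \(\Gamma\)-invariant probability measures \(\nu_\kappa\) on \(X_\kappa\). Passing to a subsequence, let \(\nu\) be the weak limit of their images in \(Y\). Since \(\sigma_i\) preserves \(z_i\) and converges to \(s_i\) locally uniformly on \(Y-Z_i\), the restriction of \(\nu\) to \(Y-Z_i\) is invariant under \(s_i\).

\subsection{Reduction to a Finite Set}

The complement of \((\C^*)^2\) in \(Y\) is a hexagon. Its \emph{corners} are the permutations of \((0,0,\infty)\) and \((\infty,\infty,0)\); at each of its other points, exactly one coordinate lies in \(\C^*\).

\begin{proposition}\label{finite}
The measure \(\nu\) is carried by \(P\) and the six corners.
\end{proposition}

\emph{Proof:} Consider the equivalence relation on \(Y\) generated by the moves \(z\mapsto s_i(z)\) for \(z\notin Z_i\). These moves preserve \(\nu\), and each point of \(P\) is alone in its class. We claim that the class of any point that is neither in \(P\) nor a corner is infinite. Set
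\[\ell_1=\log_2|z_1|,\qquad\ell_2=\log_2|z_2|+\tfrac23,\qquad\ell_3=\log_2|z_3|+\tfrac13;\]
so \(\ell_{j-1}\circ s_{j+1}=\ell_j+\frac13\) and \(\ell_{j+1}\circ s_{j-1}=\ell_j-\frac13\).

Suppose that such a class is finite, and let \(\ell_j(z)\) be the largest finite value that any of the three functions takes on it. Then \(z\in Z_{j+1}\); so two coordinates of \(z\) lie in \(\C^*\), and the class lies in \((\C^*)^2\). Since \(z\notin P\), the point \(s_j(z)\) is in the class. It has the same value of \(\ell_j\), and so it also lies in \(Z_{j+1}\). Thus
\[z_{j+1}^4=c_j^4z_{j+2}^4=\alpha_{j+1}\qquad\text{and}\qquad z_j^4=c_j^4\alpha_{j+1}^{-2}.\]
In the same way, if \(\ell_l(y)\) is the smallest value on the class, then
\[y_{l+2}^4=c_l^{-4}y_{l+1}^4=\alpha_{l+2}\qquad\text{and}\qquad y_l^4=c_l^{-4}\alpha_{l+2}^{-2}.\]
Up to order and powers of two, the coordinates are constant on a class; so \(\alpha_{j+1}=\alpha_{l+2}\). It follows that the largest and smallest values differ by less than three. The three numbers \(\log_2|z_i|\) then differ by less than four and have sum zero; so each has absolute value less than three. This contradicts \(|z_{j+1}|\in\{9,25,1/225\}\), and proves the claim.

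Let \(\Sigma\) be either \((\C^*)^2\) or the hexagon without its corners, and let \(J\subseteq\Sigma-P\) be compact. There is a bound \(b\) for the number of points of \(J\) in one class. Given any compact \(J'\subseteq\Sigma\), each point of \(J\) can be taken out of \(J'\) by a finite sequence of moves, because its class is infinite and meets \(J'\) in a finite set. Using the first such sequence in a fixed enumeration defines a Borel map \(J\rightarrow\Sigma-J'\) that is at most \(b\)-to-one and piecewise preserves \(\nu\). So \(\nu(J)\leq b\,\nu(\Sigma-J')\), and letting \(J'\) exhaust \(\Sigma\) gives \(\nu(J)=0\). \(\Box\)

\subsection{The Points of the Block}

At \(p=(u,v,w)\in P\), the ratios of the values of \(\psi_1\) and \(\psi_3\) for \((\chi',0,-\chi')\) to those for \((\chi,0,-\chi)\) are \(w^4/u\) and \(cw/u^4\), by (\ref{chi}). These ratios differ because \(cv^3\neq1\). Together with \((\chi'',-\chi'',0)\), this shows that
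\begin{equation}\label{onto}
e\mapsto(\psi_1(u),\psi_2(v),\psi_3(w))
\end{equation}
maps \(T_oM\) onto \(\C^3\).

\begin{proposition}\label{noP}
If \(e\) is general, then \(\nu(P)=0\).
\end{proposition}

\emph{Proof:} We claim that there is no sequence of points \(y_\kappa\in X_\kappa\), with \(\kappa\rightarrow0\), such that the images in \(Y\) of \(y_\kappa\) and of all three points \(\sigma_i(y_\kappa)\) converge to points of \(P\). Suppose that there is one, with \(y_\kappa\rightarrow p=(u_p,v_p,w_p)\). After a small perturbation, we may assume that \(y_\kappa\) lies in no singular fiber of any \(z_i\). Let \(p_\kappa\) be the blown-up point that continues \(p\).

Consider \(\sigma_1\) near the special fiber through \(p\), and write \(\eta_q=h_1(q)\) for the four points \(q\in P\) in this fiber. With \(A\), \(B\), and \(C\) as in (\ref{conic}), let
\[m(\eta)=\frac{u_pBv_p-C}{u_p(Av_p-B)}=v_p-v_p\,\frac{Av_p-2B+Cw_p}{Av_p-B}.\]
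By (\ref{double}), the numerators and denominators vanish at \(\eta_p\), while \(m(\eta_q)=v_q\) for the three points \(q\neq p\). So \(m\) is a M\"obius transformation. The derivative of \(Av_p-2B+Cw_p\) at \(\eta_p\) is \(\Delta'(\eta_p)/(u_pB)\neq0\); so \(m(\eta_p)\neq v_p\). Since \(m\) is injective, \(m(\eta_p)\) is not one of the four numbers \(v_q\). Neither is \(m(0)=c_1w_p\).

Pass to a subsequence along which \(\eta(y_\kappa)\) has a limit \(\eta_*\in\PP^1\). If \(\eta_*\neq\eta_p\), then (\ref{inv}) shows that \(v(\sigma_1(y_\kappa))\) converges to \(m(\eta_*)\). So \(\eta_*\) is either \(\eta_p\) or one of the four non-zero values \(m^{-1}(v_q)\). By (\ref{coord}) and Proposition \ref{image},
\[\kappa^{-1}\log\left(u(y_\kappa)/u(p_\kappa)\right)\rightarrow d_1\psi_1(u_p),\qquad\text{where }d_1=1/\eta_*-1/\eta_p.\]
The same argument applies to \(\sigma_2\) and \(\sigma_3\). Since \(uvw=1\), we obtain
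\[d_1\psi_1(u_p)+d_2\psi_2(v_p)+d_3\psi_3(w_p)=0,\]
where \((d_1,d_2,d_3)\) belongs to a finite set that does not depend on \(e\). Since (\ref{onto}) is surjective, this forces \(d_1=d_2=d_3=0\) if \(e\) is general. So \(\eta_*=\eta_p\) for each of the three involutions.

Along a subsequence, the distance from \(y_\kappa\) to \(p_\kappa\) is \(O(|z_i(y_\kappa)-z_i(p_\kappa)|)\) for some fixed \(i\); the three cases are alike, and we take \(i=1\). Then (\ref{coord}) gives
\[v(y_\kappa)-v(p_\kappa)=O\left(\kappa\,|\eta(y_\kappa)-\eta(p_\kappa)|\right).\]
The numerator and denominator in (\ref{inv}) both vanish at \(p_\kappa\). Dividing their values at \(y_\kappa\) by \(\eta(y_\kappa)-\eta(p_\kappa)\), we find that \(v(\sigma_1(y_\kappa))\) converges to \(m(\eta_p)\). This is not one of the \(v_q\), and the claim follows.

By the claim, \(P\) has an open neighborhood \(O\) in \(Y\) whose preimage in \(X_\kappa\), also written \(O\), satisfies
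\[O\cap\sigma_1(O)\cap\sigma_2(O)\cap\sigma_3(O)=\emptyset\]
for all small \(\kappa\). We may assume that the closure \(O_i\) of \(z_i^{-1}(z_i(O))\) contains no corner. Since \(\sigma_i(O)\subseteq O_i\),
\[\nu_\kappa(O)\leq\sum\nolimits_i\nu_\kappa(O-\sigma_i(O))=\sum\nolimits_i\nu_\kappa(\sigma_i(O)-O)\leq\sum\nolimits_i\nu_\kappa(O_i-O).\]
The sets \(O_i-O\) are compact, and they are \(\nu\)-null by Proposition \ref{finite}. So \(\nu_\kappa(O)\) tends to zero, and \(\nu(O)=0\). \(\Box\)

\subsection{The Corners}

Near the corners, \((\sigma_1\sigma_2)^3=\id+\kappa V+O(\kappa^2)\) for a holomorphic vector field \(V\) that depends linearly on \(e\).

\begin{proposition}\label{corners}
If \(e\) is general, then \(V\) is non-zero at every corner.
\end{proposition}

\emph{Proof:} It suffices to find, for each corner, one vector \(e\) for which \(V\) is non-zero there. We use (\ref{W}), (\ref{V}), and (\ref{dB}). Since \(\delta B\) is finite at \(u=0\) and \(u\,\delta B\) is finite at \(u=\infty\), the field \(W\) vanishes at \((0,\infty,\infty)\) and \((\infty,0,0)\).

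At \((0,0,\infty)\), in the local coordinates \((u,v)\), we have \(W=\delta B\,(1+uv^2)\,\partial/\partial v\); a symmetric formula holds at \((0,\infty,0)\). For the variation \((\chi',0,-\chi')\), we have \(\delta B(0)=-4\alpha_3\neq0\). So, at each permutation of \((0,0,\infty)\), one term of (\ref{V}) vanishes and the other two are non-zero vectors along different coordinate axes.

At \((\infty,\infty,0)\), in the local coordinates \(x=1/u\) and \(y=1/v\), we have \(W=-u\,\delta B\,(1+xy^2)\,\partial/\partial y\). For the variation \((\chi,0,-\chi)\), the value of \(u\,\delta B\) at infinity is \(4\alpha_1\alpha_2\neq0\). So the same argument applies at each permutation of \((\infty,\infty,0)\). \(\Box\)

\emph{Proof of Theorem \ref{measure}:} By Propositions \ref{finite} and \ref{noP}, the probability measure \(\nu\) is carried by the corners. Let \(q\) be a corner with \(\nu(\{q\})>0\). By Proposition \ref{corners}, there is a smooth function \(\phi\) supported near \(q\) whose derivative \(V\phi\) along \(V\) is non-zero at \(q\). But
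\[0=\kappa^{-1}\int\left(\phi\circ(\sigma_1\sigma_2)^3-\phi\right)d\nu_\kappa\rightarrow\int V\phi\,d\nu=\nu(\{q\})\,V\phi(q),\]
which is a contradiction. So, for every sufficiently small \(\kappa>0\), the group \(\Gamma\) preserves no probability measure on \(X_\kappa\). This surface is a blow-up of \(\PP^2\) at \(3+16\) points, and \(\Gamma\) is non-elementary by Proposition \ref{group}. \(\Box\)

\end{document}
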